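\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Fourier interpolation without redundancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every supercritical pair of sequences, in the sense of Kulikov, Nazarov, and Sodin, contains a pair $(\Lambda,M)$ for which $f\mapsto(f|_\Lambda,\widehat f|_M)$ is an isomorphism from the Schwartz space onto the space of rapidly decreasing sequences. Likewise, every subcritical pair is contained in such a pair once finitely many of its points have been removed. Non-redundant interpolation formulas of Radchenko--Viazovska type therefore require no arithmetic structure or regularity of the nodes. In particular, every supercritical pair carries an interpolation formula that converges in the Schwartz topology, which answers a question of Kulikov, Nazarov, and Sodin. The proof uses sigma-delta quantization to select, along the boundary of a large time-frequency rectangle, nodes that decouple the inside of the rectangle from the outside.
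\end{abstract}

\maketitle

\section{Introduction}

Let $\cS$ be the Schwartz space on the real line, and write
\[
 \widehat f(\xi)=\cF f(\xi)\coloneqq\int_\R f(x)\e^{-2\pi ix\xi}\dd x.
\]
The interpolation formula of Radchenko and Viazovska \cite{RV} recovers an even function $f$ in $\cS$ from the numbers $f(\sqrt n)$ and $\widehat f(\sqrt n)$, $n\ge0$. It does so with essentially no waste: apart from a single relation coming from Poisson summation, these numbers form two arbitrary rapidly decreasing sequences \cite[Theorem~2]{RV}. The construction rests on modular forms, and it is natural to ask how exceptional this phenomenon is.

We say that a pair $(\Lambda,M)$ of subsets of $\R$, with counting functions of polynomial growth, is a \emph{complete interpolating pair} if
\[
 f\longmapsto (f|_\Lambda,\widehat f|_M)
\]
is a topological isomorphism from $\cS$ onto the space of pairs of sequences that decay faster than every power of $|\lambda|$ and $|\mu|$, respectively. In this case
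\begin{equation}\label{eq:formula}
 f=\sum_{\lambda\in\Lambda}f(\lambda)a_\lambda+\sum_{\mu\in M}\widehat f(\mu)b_\mu,\qquad f\in\cS,
\end{equation}
with convergence in $\cS$, where $a_\lambda$ and $b_\mu$ are the preimages of the unit vectors. No node can be omitted, and all the samples can be prescribed freely.

Fix $1<p,q<\infty$ with $1/p+1/q=1$. Following Kulikov, Nazarov, and Sodin \cite{KNS}, we call a pair of increasing sequences $(\lambda_j)_{j\in\Z}$ and $(\mu_j)_{j\in\Z}$, unbounded in both directions, \emph{supercritical} if
\[
 \limsup_{|j|\to\infty}|\lambda_j|^{p-1}(\lambda_{j+1}-\lambda_j)<\tfrac12,\qquad
 \limsup_{|j|\to\infty}|\mu_j|^{q-1}(\mu_{j+1}-\mu_j)<\tfrac12,
\]
and \emph{subcritical} if the two corresponding lower limits exceed $\tfrac12$. They proved that supercritical pairs are uniqueness pairs for $\cS$ and that subcritical pairs are not. Our main result finds a complete interpolating pair behind every instance of either alternative.

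\begin{theorem}\label{thm:main}
\textup{(a)} Every supercritical pair contains a complete interpolating pair.

\textup{(b)} Every subcritical pair is, after removal of finitely many points, contained in a complete interpolating pair.
\end{theorem}

The constant $\tfrac12$ is sharp in both parts, and the finite exceptional set in (b) cannot be avoided; see Section~\ref{sec:conclude}.

It was shown in \cite{KNS} that supercritical pairs carry interpolation formulas in a scale of Sobolev spaces. Those formulas are infinitely redundant, their coefficient functions depend on the space, and it was left open whether there is a formula converging in $\cS$. Cassese and Ramos \cite{CR} obtained one for a subclass of pairs. Part (a) gives one for all supercritical pairs and at the same time removes the redundancy. As far as we know, the non-redundant formulas of this kind in the literature come either from modular forms \cite{RV,BRS} or from small perturbations of such formulas. For instance, Ramos and Sousa \cite{RS} treated the nodes $\sqrt{n+\varepsilon_n}$ with $|\varepsilon_n|\le\delta n^{-5/4}$; see also \cite{CR}. Uniqueness pairs of critical density for all $p$ were found by Lysen \cite{Lysen}. The classical model for Theorem~\ref{thm:main} is a theorem of Seip \cite{Seip} on the Paley--Wiener space: a separated sequence of more than critical density contains a complete interpolating sequence, and one of less than critical density is contained in one.

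The same proof applies to Fourier-invariant functions, for which a single sequence suffices.

\begin{theorem}\label{thm:invariant}
Let $0\le\lambda_0<\lambda_1<\cdots$ tend to infinity, with $\limsup\lambda_n(\lambda_{n+1}-\lambda_n)<\tfrac12$. There is a subsequence $\Lambda$ such that $f\mapsto f|_\Lambda$ is a topological isomorphism from $\{f\in\cS:\widehat f=f\}$ onto the space of rapidly decreasing sequences on $\Lambda$.
\end{theorem}

By Huxley's bound for prime gaps \cite{Huxley}, the fifth roots of the primes satisfy the hypothesis. So do the sequences $\sqrt n/[\log(\e+n)]^\beta$, $\beta>0$, which motivated this work. Bondarenko and Seip \cite{BS} showed that for $\beta\le\tfrac12$ they admit free interpolation, but not uniqueness, in a space of Fourier-invariant functions of very low smoothness. In $\cS$ they give uniqueness but not free interpolation. Theorem~\ref{thm:invariant} says that a suitable subsequence has both properties.

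We deduce the two theorems in Section~\ref{sec:gap} from a finite-dimensional statement. It asserts that one can discard the nodes inside a large time-frequency rectangle, and some of those near its boundary, in such a way that every singular value of the remaining sampling operator is either polynomially bounded below or smaller than any power of the size of the rectangle. The nodes kept near the boundary are chosen in Section~\ref{sec:select}. They are irregular, but their generating function agrees with $\sin\pi x^2$ to high order away from the real axis. Section~\ref{sec:model} uses this to reduce the analysis at the four corners of the rectangle to an explicit convolution equation. The proof is completed in Sections~\ref{sec:super} and~\ref{sec:sub}.

In what follows, $\norm{\cdot}$ is the norm of $L^2$ or $\ell^2$. The positive constants $c$ and $C$, which may also appear as exponents, can vary from one occurrence to the next and depend on $p$ and on the given sequences. Results from \cite{KNS} are numbered as in the arXiv version.

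\section{A gap theorem for spaces of Hermite expansions}\label{sec:gap}

We regard a pair $(\Lambda,M)$ as a single set of \emph{nodes}, the disjoint union of $\Lambda$ and $M$. For a node $\nu$, we let $f[\nu]$ be $f(\nu)$ or $\widehat f(\nu)$, according to the type of $\nu$. For a set of nodes $\cO$, put
\[
 \norm f_{\cO}^2\coloneqq\sum_{\nu\in\cO}|f[\nu]|^2.
\]
A pair is \emph{separated} if $\lambda_{j+1}-\lambda_j\ge c(1+|\lambda_j|)^{1-p}$ and $\mu_{j+1}-\mu_j\ge c(1+|\mu_j|)^{1-q}$. Every supercritical pair contains a separated supercritical pair $\cN$ \cite[Claim~1]{KNS}, and for such a pair \cite[Theorem~2]{KNS} gives
\begin{equation}\label{eq:KNS}
 \norm f^2\le C\sum_{\nu\in\cN}(1+|\nu|)^C|f[\nu]|^2,\qquad f\in\cS.
\end{equation}

Let $E_N$ be the span of the Hermite functions $\psi_0,\dots,\psi_N$, that is, of the first eigenfunctions of $\mathcal L=-(4\pi)^{-1}\mathrm d^2/\mathrm dx^2+\pi x^2$. This space is invariant under $\cF$. The recurrence relations give $|x^kf(x)|\le C_kN^{k/2+1}\norm f$ for $f$ in $E_N$. Hence, for such $f$ and every $k$,
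\begin{equation}\label{eq:hermite}
 |f[\nu]|\le CN\norm f\quad\text{for all }\nu,\qquad
 |f[\nu]|\le C_k|\nu|^{-k}\norm f\quad\text{for }|\nu|\ge N.
\end{equation}
We fix an integer $A\ge4\max(p,q)+1$.

\begin{theorem}\label{thm:gap}
Let $\cN$ be a separated supercritical pair, and let $\cN_0$ be empty or a subcritical pair. There are numbers $\varepsilon_n$, decaying faster than every power of $n$, such that for all large $n$ we can find a set of nodes $\cO_n$ and a space $V_n$ with $E_n\subset V_n\subset E_{n^A}$ and the following properties.
\begin{enumerate}
\item[(i)] The nodes of $\cO_n$ have modulus at least $n$, and at most $t^C$ of them have modulus at most $t$. Every node of $\cN_0$ of modulus at least $n^A$ lies in $\cO_n$. If $\cN_0$ is empty, then $\cO_n\subset\cN$.
\item[(ii)] $\norm f_{\cO_n}\le\varepsilon_n\norm f$ for $f$ in $V_n$.
\item[(iii)] $\norm f_{\cO_n}\ge n^{-C}\norm f$ for $f$ in $E_{n^{A^2}}\ominus V_n$.
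\item[(iv)] Any data $d$ on $\{\nu\in\cN_0\setminus\cO_n:|\nu|\ge n^{1/A}\}$ are interpolated by some $f$ in $V_n$ with $\norm f\le n^C\norm d$.
\end{enumerate}
If $p=2$, $\cN_0$ is empty, and $\cN=(\Lambda,\Lambda)$ with $\Lambda=-\Lambda$, then we may also arrange that $\cF V_n=V_n$.
\end{theorem}

Given this result, we can choose the nodes one block at a time. A contraction argument over widely spaced scales is also used, for a different purpose, by Zelent \cite{Zelent}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (a), let $\cN$ be a separated supercritical pair inside the given one, and let $\cN_0$ be empty. For (b), let $\cN_0$ be the given pair and $\cN$ any separated supercritical pair. Take a large integer $n_0$ and put
\[
 n_j\coloneqq n_0^{A^j},\qquad W_0\coloneqq V_{n_0},\qquad W_j\coloneqq V_{n_j}\ominus V_{n_{j-1}}\quad(j\ge1).
\]
The exponents $C$ below do not depend on $n_0$. We have $W_j\subset E_{n_{j+1}}$ and $W_j\perp E_{n_{j-1}}$. Therefore $\cS$ consists of the sums $f=\sum f_j$, $f_j\in W_j$, for which all the norms
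\[
 |f|_k\coloneqq\sum_{j\ge0}n_j^k\norm{f_j}
\]
are finite, and these norms define its topology.

Let $P_j$ be the set of nodes of modulus at most $n_{j+1}$ in $\cO_{n_{j-1}}$ if $j\ge1$, and in $\cN$ if $j=0$. It has at most $n_j^C$ elements. By (iii), \eqref{eq:KNS}, and \eqref{eq:hermite},
\begin{equation}\label{eq:lower}
 \max_{\nu\in P_j}|f[\nu]|\ge n_j^{-C}\norm f,\qquad f\in W_j.
\end{equation}
Set $\Gamma_0\coloneqq\emptyset$ and $\Gamma_j\coloneqq(\cN_0\cap\cO_{n_{j-1}})\setminus\cO_{n_j}$, so that $\Gamma_j\subset P_j$. By (iv), data $d$ on $\Gamma_j$ are interpolated by an element of $V_{n_j}$ of norm at most $n_j^C\norm d$. By (ii), its projection onto $W_j$ interpolates $d$ with an error of at most $\norm d/2$. Thus the sampling map $W_j\to\ell^2(\Gamma_j)$ has a right inverse of norm at most $n_j^C$.

Let $W_j'$ be the kernel of this map. We take a Fekete set for $W_j'$ in $P_j$, that is, $\dim W_j'$ nodes maximizing the modulus of the sampling determinant. This determinant is nonzero by \eqref{eq:lower}, and Cramer's rule shows that the associated Lagrange functions are bounded by $1$ on $P_j$. Their norms are then at most $n_j^C$, again by \eqref{eq:lower}. Let $N_j$ be the union of $\Gamma_j$ and the Fekete set, and let $T_{ij}\colon W_j\to\ell^2(N_i)$ be the sampling map. By what we have just seen, together with \eqref{eq:hermite} and (ii), $T_{jj}$ is invertible and
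\[
 \|T_{jj}^{-1}\|\le n_j^C,\qquad
 \norm{T_{ij}}\le n_j^C\quad(i\le j),\qquad
 \norm{T_{ij}}\le\varepsilon_{n_{i-1}}\quad(i>j).
\]

We use the norms $|\cdot|_k$ also for sequences $d=(d_i)$ with $d_i\in\ell^2(N_i)$, and write $\mathfrak s$ for the resulting Fr\'echet space. Split $T=(T_{ij})$ as $T^++T^-$, where $T^+$ contains the blocks with $i\le j$. By back substitution, the block $(i,j)$ of $(T^+)^{-1}$ is a sum of at most $2^j$ products, each of norm at most $\prod_{l\le j}n_l^{2C}\le n_j^{4C}$. It follows that $T^+\colon\cS\to\mathfrak s$ is an isomorphism, and that
\[
 |(T^+)^{-1}d|_k\le|d|_{k+k_0},\qquad k\ge0,
\]
with $k_0$ independent of $n_0$. Moreover,
\[
 |T^-f|_k\le|f|_0\sum_{i\ge1}n_i^k\varepsilon_{n_{i-1}}.
\]
The last sum is finite for every $k$, and it is at most $\tfrac12$ for $k=k_0$ if $n_0$ is large. Hence $Q\coloneqq T^-(T^+)^{-1}$ is a strict contraction of the Banach space with norm $|\cdot|_{k_0}$, and it maps that space continuously into $\mathfrak s$. So $(I+Q)^{-1}=I-Q(I+Q)^{-1}$ is continuous on $\mathfrak s$, and $T=(I+Q)T^+$ is an isomorphism from $\cS$ onto $\mathfrak s$.

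Since $T$ is onto, the sets $N_j$ are disjoint. We have $\#N_j\le n_j^C$, and $n_{j-1}\le|\nu|\le n_{j+1}$ for $\nu$ in $N_j$ and $j\ge1$. Thus $\mathfrak s$ is the space of rapidly decreasing sequences on $\bigcup N_j$, and this union is a complete interpolating pair. In case (a) it lies in $\cN$. In case (b) it contains $\bigcup\Gamma_j=\cN_0\cap\cO_{n_0}$, which omits only finitely many nodes of $\cN_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:invariant}]
We thin out the sequence and reflect it in the origin to get a separated supercritical pair as in the last sentence of Theorem~\ref{thm:gap}. The spaces $W_j$ are then invariant under $\cF$, so the preceding proof applies to their subspaces $\{f\in W_j:\widehat f=f\}$. On these subspaces the four nodes of modulus $\lambda$ all give the functional $f\mapsto f(\lambda)$. We may therefore take the Fekete sets from the given sequence.
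\end{proof}

It remains to prove Theorem~\ref{thm:gap}.

\section{Selection of the critical nodes}\label{sec:select}

The next lemma adapts high-order sigma-delta quantization \cite{DD} to irregular points. The device of passing the quantization errors to widely spaced later positions, which keeps the scheme stable, is due to G\"unt\"urk \cite{Gunturk}.

\begin{lemma}\label{lem:select}
Let $0<c<\tfrac12$, and let $r$ be a positive integer. Let $(t_i)_{i\in\Z}$ be an increasing sequence with $t_{i+1}-t_i\le1/c$, and let $Z_0$ be a set disjoint from it such that $Z_0\cup\{t_i\}$ is $c$-separated. Suppose that the measure $\sigma\coloneqq\mathrm dt-\sum_{\tau\in Z_0}\delta_\tau$ satisfies
\[
 c\le\sigma([t_i,t_{i+1}))\le1-c,\qquad i\in\Z.
\]
Then there are a set $Z$ with $Z_0\subset Z\subset Z_0\cup\{t_i\}$ and an entire function $S$ such that
\begin{gather}
 C_{c,r}^{-1}\le\frac{|S(z)|}{\min(1,\dist(z,Z))\,\e^{\pi|\im z|}}\le C_{c,r},\label{eq:sine-type}\\
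 |S(z)-\sin\pi z|\le C_{c,r}\,\e^{\pi|\im z|}(1+|\im z|)^{-r}.\label{eq:sine-close}
\end{gather}
\end{lemma}

\begin{proof}
All constants in this proof depend only on $c$ and $r$. Let $K$ be a large integer, and let $\ell_{i0},\dots,\ell_{ir}$ be the Lagrange polynomials for the points $s_{ik}\coloneqq t_{i+K^k}$, $0\le k\le r$. The distance $|s_{ik}-s_{im}|$ is comparable to $K^{\max(k,m)}$ when $k\ne m$. Hence on $[t_i,t_{i+1}]$ we have $\ell_{ik}=O(1/K)$ for $k\ge1$, and consequently $\ell_{i0}=1+O(1/K)$. For a measure $\rho$ on this interval, put
\[
 L_i\rho\coloneqq\sum_{k=0}^r\Bigl(\int\ell_{ik}\dd\rho\Bigr)\delta_{s_{ik}}.
\]
Then $\rho-L_i\rho$ annihilates the polynomials of degree at most $r$, so it is the derivative of order $r+1$ of a function supported in $[t_i,s_{ir}]$.

Start at an index $i_0$, and choose $e_{i_0}$ in $[-\tfrac12,\tfrac12]$ so that $e_{i_0}-t_{i_0}+\tfrac12$ is an integer. We define recursively numbers $e_i$ in $[-\tfrac12,\tfrac12]$ and measures
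\[
 \rho_i\coloneqq e_i\delta_{t_i}+\sigma|_{[t_i,t_{i+1})}.
\]
For $i>i_0$, let $v_i$ be the mass of $\sum_{i_0\le j<i}L_j\rho_j$ at $t_i$. At most $r+1$ terms contribute, and
\[
 v_i=e_{i-1}+\sigma([t_{i-1},t_i))+O(1/K).
\]
If $K$ is fixed large enough, then $v_i$ lies in $[-\tfrac12,\tfrac32]$. We may thus write $v_i=\vartheta_i+e_i$ with $\vartheta_i\in\{0,1\}$ and $|e_i|\le\tfrac12$. Let $Z$ consist of $Z_0$ and those $t_i$ for which $\vartheta_i=1$. By construction,
\[
 e_{i_0}\delta_{t_{i_0}}+\sigma|_{[t_{i_0},\infty)}-\sum_{i>i_0}\vartheta_i\delta_{t_i}=\sum_{i\ge i_0}(\rho_i-L_i\rho_i).
\]
Integrating, we find that
\[
 t-\tfrac12-N(t)=\Theta^{(r)}(t),\qquad t>t_{i_0},
\]
where $N$ is an integer-valued counting function for $Z$, and $\Theta,\Theta',\dots,\Theta^{(r)}$ are bounded independently of $i_0$. Letting $i_0\to-\infty$ along a suitable subsequence, we obtain a set $Z$ for which this holds on all of $\R$.

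The function $t-\tfrac12-\lfloor t\rfloor$ is the $r$th derivative of a periodic function. Therefore the bounded integer-valued function $\omega(t)\coloneqq N(t)-\lfloor t\rfloor$ has bounded primitives of orders $1,\dots,r$. For nonreal $z$, define
\[
 H(z)\coloneqq\int_\R\frac{\omega(t)}{z-t}\dd t,\qquad S(z)\coloneqq\e^{H(z)}\sin\pi z,
\]
the integral being improper. Integrating by parts $r$ times, we get $H(z)=O(|\im z|^{-r})$. This proves both estimates when $|\im z|\ge1$.

Near a real point $x$, we split off the integral over $(a,b)$, where $a$ and $b$ are continuity points of $\omega$ and $x-a$ and $b-x$ lie in $[2,3]$. One integration by parts shows that the rest is holomorphic and uniformly bounded for $|z-x|\le1$. The exponential of the integral over $(a,b)$ equals
\[
 \frac{(z-a)^{\omega(a)}}{(z-b)^{\omega(b)}}\prod_{\tau\in Z\cap(a,b)}(z-\tau)\prod_{m\in\Z\cap(a,b)}(z-m)^{-1}.
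\]
Hence $S$ extends to an entire function, and both estimates hold for $|\im z|\le1$ as well.
\end{proof}

We now fix the rectangle. Given $n$, put
\[
 R\coloneqq n^{\max(p,q)},\qquad X\coloneqq R^{2/p},\qquad Y\coloneqq R^{2/q},
\]
so that $XY=R^2$ and $X^{p-1}=Y$. The unitary dilation $f(x)\mapsto(X/R)^{1/2}f(Xx/R)$ takes the rectangle $[-X,X]\times[-Y,Y]$ to the square $[-R,R]^2$. It multiplies samples by $(X/R)^{\pm1/2}$, which is harmless since we allow polynomial losses. \emph{Unless otherwise stated, we work from now on in the dilated variables.} Writing $\cN=(\Lambda,M)$, we have, for a fixed $\theta<1$, all large $n$, and all $u\ge\tfrac12$,
\begin{equation}\label{eq:gaps}
 \text{every gap of $\Lambda$ that meets $\{|x|\ge Ru^{1/p}\}$ has length at most }\frac{\theta}{2Ru^{1/q}}.
\end{equation}
The same holds for $M$ with $p$ and $q$ interchanged. We will use three auxiliary lengths,
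\[
 \ell\coloneqq R^{1/8},\qquad L\coloneqq R^{1/4},\qquad B\coloneqq R^{1/2}.
\]

We apply Lemma~\ref{lem:select} to the squares of the spatial nodes in $[R-10L,R+10L]$, as follows. Suppose first that $\cN_0$ is empty. By \eqref{eq:gaps} and separation, the squares of the points of $\Lambda$ in this interval have gaps in $[c,1-c]$. We continue them in both directions with gaps $\tfrac12$ to get $(t_i)$, and we take $Z_0=\emptyset$.

If $\cN_0$ is subcritical, we let $Z_0$ consist of the squares of its spatial nodes in the interval. This finite set is $(1+c)$-separated. We start $(t_i)$ with gaps $\tfrac12$ far to the left of $Z_0$. Given $t_i$, the function $t\mapsto\sigma([t_i,t))$ first reaches $\tfrac23$ at some $t^*\le t_i+C$. There is then no point of $Z_0$ in $(t^*-\tfrac16,t^*)$, and we put $t_{i+1}\coloneqq t^*-\tfrac1{12}$. The hypotheses of the lemma hold in both cases with $c$ independent of $R$.

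We choose $r=r(R)$ tending to infinity so slowly that $C_{c,r}\le R$. This yields an entire function $S_+$. The spatial nodes near $-R$ yield $S_-$ in the same way. Put
\[
 F(x)\coloneqq S_\pm(x^2),\qquad\pm x\ge1,
\]
and join the two pieces by a fixed smooth partition of unity. We construct $G$ likewise from the frequency nodes. The zeros of $F$ and $G$ with modulus in $[R-9L,R+9L]$, viewed as spatial and frequency nodes respectively, will be called the \emph{critical nodes}. We define
\[
 \cO_n\coloneqq\{\text{critical nodes }\nu:|\nu|\ge R-5L\}\cup\{\nu\in\cN\cup\cN_0:|\nu|\ge R\}.
\]
Every node of $\cN_0$ with modulus in $[R-9L,R+9L]$ is critical, and if $\cN_0$ is empty, then all critical nodes lie in $\cN$. Since $n^2\le X,Y\le n^A$, part (i) of Theorem~\ref{thm:gap} follows. In the symmetric case of that theorem we use the same function $S$ four times, so that $\|\widehat f\|_{\cO_n}=\norm f_{\cO_n}$.

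\section{The convolution equation at the corners}\label{sec:model}

All functions now depend on $R$, and estimates are uniform in any further parameters, such as the choice of a node. A quantity is \emph{negligible} if it is $O(R^{-k})$ for every $k$. A function is negligible if all its Schwartz seminorms are, and $f\equiv g$ means that $f-g$ is negligible. A function is \emph{moderate} if each of its seminorms is bounded by some power of $R$.

A moderate function $f$ \emph{lives in} a set $E$ if its norm in $L^2(\R\setminus E)$ is negligible, and it has \emph{spectrum in} $E$ if $\widehat f$ lives in $E$. We write
\[
 f\prec t\quad\text{if $f$ is moderate and lives in }[-t,t].
\]
By the standard interpolation inequalities for derivatives, a moderate function with negligible $L^2$ norm is negligible. For the same reason, $f\prec t$ implies that $\sup_{|x|\ge t}|x^jf^{(k)}(x)|$ is negligible for all $j$ and $k$.

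A \emph{cutoff} is a smooth function $0\le\chi\le1$, with each derivative bounded independently of $R$, such that $\chi$ or $1-\chi$ is supported in $[-R^C,R^C]$. Its Fourier transform is negligible outside $[-\ell,\ell]$. So multiplication by $\chi$ enlarges the spectrum by at most $\ell$, and the Fourier multiplier $\chi(D)$ enlarges the set in which a function lives by at most $\ell$.

We call a moderate function \emph{slow} if it lives within $O(B)$ of $\{-R,R\}$ and has spectrum within $O(B)$ of $0$. We call it a \emph{corner function of type} $(\epsilon,\epsilon')\in\{\pm\}^2$ if it lives within $O(B)$ of $\epsilon R$ and has spectrum within $O(B)$ of $\epsilon'R$. Put
\[
 \gamma(x)\coloneqq\e^{i\pi x^2},\qquad s(x)\coloneqq\sin\pi x^2,\qquad Jg(x)\coloneqq g(-x).
\]
If a cutoff $\chi$ is supported within $O(B)$ of $\epsilon R$, then integration by parts shows that $\gamma\chi$ has spectrum within $O(B)$ of $\epsilon R$. Hence the functions $\gamma g$ with $g$ slow are exactly the sums of corner functions of types $(+,+)$ and $(-,-)$. The functions $\overline\gamma g$ correspond in the same way to the other two types. The Fourier transform interchanges these two classes.

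Let $U$ be convolution with $\gamma$. This is the Fourier multiplier $\e^{iw(y)}$, where $w(y)\coloneqq\pi/4-\pi y^2$. Completing the square, we get
\begin{equation}\label{eq:chirp}
 \cF(\gamma g)=\overline\gamma\,Ug,\qquad
 \cF(\overline\gamma g)=\gamma\,U^{-1}Jg,\qquad
 2i\cF(sg)=\overline\gamma\,Ug-\gamma\,U^{-1}Jg.
\end{equation}
In particular, $U$ and $U^{-1}$ preserve the class of slow functions, as well as the subclass of those living near $R$. The operator that governs the corners is
\[
 \cA\coloneqq U-U^{-1}J.
\]
It can be inverted without moving anything appreciably outwards.

\begin{lemma}\label{lem:model}
Let $t=R+O(L)$.
\begin{enumerate}
\item[(a)] If $h\prec t$ is slow, then there is a slow $g$ with $g,Ug\prec t+\ell$ and $\cA g-h\prec R-B$.
\item[(b)] If $g$ is slow and $\cA g\equiv U^{-1}h_{-1}+h_0+Uh_1$ with slow $h_m\prec t$, then $g\prec t+\ell$.
\end{enumerate}
\end{lemma}

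\begin{proof}
We treat even and odd parts separately and then keep only the halves living near $R$. We may thus assume that all functions live near $R$, and replace $\cA$ by the multiplier $a\coloneqq\e^{iw}\mp\e^{-iw}$.

Let $0<\im y\le\tfrac14$. If $|\re y|\le\tfrac14$, then $3\pi/16\le\re w\le5\pi/16$. Otherwise $|\im w|\ge\frac\pi2\im y$. In both cases $|a(y)|\ge c\,\e^{|\im w|}\im y$, and so
\[
 \bigl|\e^{imw(y)}/a(y)\bigr|\le C/\im y,\qquad m=-1,0,1.
\]
These three functions therefore have tempered boundary values on $\R$. Let $k_m$ be the inverse Fourier transforms of the boundary values. They are tempered distributions independent of $R$. If $\varphi$ is smooth and supported in $[-1,1]$, then integration along $\im y=\tfrac14$ gives
\[
 |k_m*\varphi(x)|\le C\e^{-\pi x/2}\norm\varphi_{C^2}.
\]
Also, the convolution of $k_m$ with a negligible function is negligible on $[-R^2,R^2]$. Using a partition of unity, we conclude that
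\begin{equation}\label{eq:causal}
 k_m*h\text{ is negligible on }[t+\ell,R^2]\text{ whenever }h\prec t.
\end{equation}
In (b), we convolve the equation with $k_0$. We find that $g-\sum_mk_m*h_m$ is negligible on $[-R^2,R^2]$, and \eqref{eq:causal} gives the result.

In (a), we may assume after a negligible change that $\widehat h$ is supported in $[-C_1B,C_1B]$, with $C_1\ge1$. Put $g\coloneqq\chi\cdot(k_0*h)$, where $\chi$ is a cutoff equal to $1$ for $|x-R|\le8C_1B$ and supported within $O(B)$ of $R$. Then $g$ is slow, and $g\prec t+\ell$ by \eqref{eq:causal}.

Let $\zeta$ be a cutoff equal to $1$ on $[-2C_1B,2C_1B]$ and supported within distance $1$ of this interval. The convolution kernel $\kappa_m$ of $\zeta(D)U^m$ satisfies $\kappa_m\prec3C_1B$, by integration by parts. We have $U^mg\equiv\kappa_m*g$ and $\kappa_m*(k_0*h)=k_m*h$. Hence $U^mg-k_m*h$ is negligible for $|x-R|\le5C_1B$. Both terms are negligible on $[R+5C_1B,R^2]$. Now \eqref{eq:causal} gives $Ug\prec t+\ell$, and the identity $k_1\mp k_{-1}=\delta_0$ gives $\cA g-h\prec R-B$.
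\end{proof}

The next lemma lets us pass between $s$ and the irregular functions $F$ and $G$. The main point is (a), which says that the difference cannot be seen from the critical nodes on the other side of the Fourier transform.

\begin{lemma}\label{lem:F}
The following statements hold for $F$, and equally for $G$.
\begin{enumerate}
\item[(a)] If $g$ is slow, then $\cF[(F-s)g]\prec R-B$.
\item[(b)] For every critical zero $\lambda$ of $F$ there is a moderate $h$ living in $[\lambda-\ell,\lambda+\ell]$ such that $\widehat h\prec|\lambda|+\ell$, $h(\lambda)=1$, and $h$ is negligible at the other critical zeros of $F$.
\item[(c)] Suppose that $\widehat f\prec R+L$ and that $f$ is negligible at the zeros of $F$ with modulus in $[R-5L,R+5L]$. If $\chi$ is a cutoff supported in $R-4L\le|x|\le R+4L$, then $\chi f\equiv Fg$ for some slow $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry it is enough to work near $R$, where $F(x)=S(x^2)$ with $S=S_+$. Cauchy's estimates give $|F^{(k)}(x)|\le C_kR(1+|x|)^k$. So multiplication by $F$ preserves moderate functions and negligible functions.

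(a) Multiply $g$ by $\e^{(x-R)^2/B^2}$ on the set where it lives, and then truncate the spectrum. This shows that $g\equiv g_1\coloneqq\e^{-(x-R)^2/B^2}g_2$, where $g_2$ is moderate and $\widehat g_2$ is supported within $O(B)$ of $0$. Thus $g_1$ is entire, and
\[
 |g_1(x+iy)|\le R^C\e^{-(x-R)^2/B^2},\qquad|y|\le1/B.
\]
We compute the Fourier transform of $(S(x^2)-s(x))g_1(x)$ at $\xi$ by integrating along the line $y=-\operatorname{sgn}(\xi)/B$. By \eqref{eq:sine-close}, its modulus is at most
\[
 R^C\e^{-2\pi(|\xi|-R)/B}\int_\R\e^{2\pi(|x|-R)/B-(x-R)^2/B^2}\Bigl(1+\frac{|x|}B\Bigr)^{-r}\dd x.
\]
The integral is at most $CB\bigl((R/2B)^{-r}+\e^{-cR}\bigr)$, which is negligible because $r\to\infty$.

(b) By \eqref{eq:sine-type}, $|F'(\lambda)|\ge1$. Take
\[
 h(z)\coloneqq\frac{S(z^2)\,\e^{-(z-\lambda)^2}}{F'(\lambda)(z-\lambda)}.
\]
Integration along $\im z=\pm1$ gives $|\widehat h(\xi)|\le R^C\e^{2\pi(\lambda-|\xi|)}$. The other properties are immediate.

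(c) We may assume that $\widehat f$ is supported in $[-R-2L,R+2L]$, so that
\[
 |f(x+iy)|\le R^C\e^{2\pi(R+2L)|y|}.
\]
Consider the rectangle $\Omega\coloneqq\{a\le x\le b,\ |y|\le1/L\}$. Here $a\in[R-5L,R-5L+1]$ and $b\in[R+5L-1,R+5L]$ are chosen at distance at least $c/R$ from the zeros of $F$. On $\partial\Omega$, \eqref{eq:sine-type} gives $|S(z^2)|\ge R^{-C}\e^{2\pi x|y|}$, and hence $|f(z)/S(z^2)|\le R^C$. The function
\[
 g_1(x)\coloneqq\frac1{2\pi i}\int_{\partial\Omega}\frac{f(z)\dd z}{S(z^2)(z-x)}
\]
therefore satisfies $|g_1^{(k)}|\le C_kR^CL^k$ on $[R-4L,R+4L]$, with the exponent $C$ independent of $k$. Since $B=L^2$, it follows that $\chi g_1$ is slow. By the residue theorem,
\[
 f(x)=F(x)g_1(x)+\sum_{\lambda}\frac{f(\lambda)F(x)}{F'(\lambda)(x-\lambda)},\qquad a<x<b,
\]
where $\lambda$ runs over the $O(RL)$ zeros of $F$ in $(a,b)$. The sum, multiplied by $\chi$, is negligible.
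\end{proof}

\section{The supercritical part of the gap theorem}\label{sec:super}

We first show that the critical nodes are few enough to allow interpolation, and yet numerous enough to confine a function to the inside of the square. The Fourier transform replaces $(F,G)$ by $(G,JF)$, which is a pair of the same form. So the two types of nodes play symmetric roles.

\begin{lemma}\label{lem:interpolate}
For every critical node $\nu$ there is a function $v_\nu$ with $v_\nu,\widehat v_\nu\prec|\nu|+2\ell$ such that $v_\nu[\nu']-\delta_{\nu\nu'}$ is negligible for all critical nodes $\nu'$.
\end{lemma}

\begin{proof}
We may assume that $\nu$ is a zero $\lambda$ of $F$. Let $h$ be as in Lemma~\ref{lem:F}(b), and put $t\coloneqq|\lambda|+\ell$. The parts of $\widehat h$ near $R$ and $-R$ are corner functions. Hence there are slow $b_1,b_2\prec t$ with
\[
 2i\widehat h-\overline\gamma b_1-\gamma b_2\prec R-B.
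\]
Lemma~\ref{lem:model}(a) provides a slow $g$ with $\cA g+b_1+b_2\prec R-B$, such that both $g$ and $g^*\coloneqq-Ug-b_1$ are $\prec t+\ell$. By \eqref{eq:chirp}, up to terms that are $\prec R-B$,
\[
 2i\cF(h+sg)=\overline\gamma(b_1+Ug)+\gamma(b_2-U^{-1}Jg)=-\overline\gamma g^*+\gamma g^*=2isg^*.
\]
Now set
\[
 v_\nu\coloneqq h+Fg+\cF^{-1}[(G-s)g^*].
\]
Lemma~\ref{lem:F}(a), applied to $G$ and to $F$, gives
\[
 v_\nu-h-Fg\prec R-B,\qquad\widehat v_\nu-Gg^*\prec R-B.
\]
All critical nodes have modulus greater than $R-B$, so $v_\nu$ has the required properties.
\end{proof}

\begin{lemma}\label{lem:confine}
Suppose that $f,\widehat f\prec R+L$ and that $f[\nu]$ is negligible at all critical nodes with $|\nu|\ge R-5L$. Then $f,\widehat f\prec R-2L$.
\end{lemma}

\begin{proof}
Put $t\coloneqq R-3L$. By Lemma~\ref{lem:F}(c), there are slow $g$ and $g^*$ such that $u\coloneqq f-Fg\prec t$ and $u^*\coloneqq\widehat f-Gg^*\prec t$. Then
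\[
 \cF(sg)-sg^*=u_1+\widehat u_2,
\]
where
\[
 u_1\coloneqq u^*-\cF[(F-s)g],\qquad u_2\coloneqq\cF^{-1}[(G-s)g^*]-u.
\]
By Lemma~\ref{lem:F}(a), $u_1,u_2\prec t$. In view of \eqref{eq:chirp}, we have
\begin{equation}\label{eq:corners}
 \overline\gamma\,(Ug+g^*)-\gamma\,(U^{-1}Jg+g^*)=2i(u_1+\widehat u_2).
\end{equation}

Let $\chi_\pm$ be cutoffs supported within $O(B)$ of $\pm R$ and equal to $1$ within a sufficiently large multiple of $B$ of $\pm R$. The operator
\[
 \Pi\coloneqq\chi_+\,\chi_-(D)+\chi_-\,\chi_+(D)
\]
maps moderate functions to sums of corner functions of types $(+,-)$ and $(-,+)$. Up to negligible errors, it fixes the first term on the left of \eqref{eq:corners} and annihilates the second. Moreover, $\Pi u_1\prec t+\ell$ and $\cF^{-1}\Pi\widehat u_2\prec t+\ell$. Thus $2i\Pi u_1=\overline\gamma h$ and $2i\Pi\widehat u_2=\cF(\gamma h_1)=\overline\gamma\,Uh_1$, with slow $h,h_1\prec t+\ell$. We conclude that
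\[
 Ug+g^*\equiv h+Uh_1.
\]
The other two corners give in the same way
\[
 U^{-1}Jg+g^*\equiv\widetilde h+U^{-1}h_{-1}
\]
with slow $\widetilde h,h_{-1}\prec t+\ell$. We subtract and apply Lemma~\ref{lem:model}(b) to get $g\prec t+2\ell$. Hence $f\prec R-2L$, and the same holds for $\widehat f$ by symmetry.
\end{proof}

Outside the square we use the supercritical density. As in \cite{KNS}, the tool is Wirtinger's inequality in the form \cite[Lemma~1]{KNS}
\begin{equation}\label{eq:wirtinger}
 \int_a^b|g|^2\le(1+\delta)\Bigl(\frac{b-a}\pi\Bigr)^2\int_a^b|g'|^2+(1+\delta^{-1})(b-a)\bigl(|g(a)|^2+|g(b)|^2\bigr),\qquad\delta>0.
\end{equation}
From now on $E_N$ also denotes the dilated Hermite space. The unit vectors $f$ of $E_{n^{A^2}}$ are uniformly moderate, and $f,\widehat f\prec R^C$ by \eqref{eq:hermite}.

\begin{lemma}\label{lem:outer}
Let $f$ be a unit vector in $E_{n^{A^2}}$. Then, up to a negligible error,
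\[
 \norm f_{L^2(|x|\ge R+1)}+\|\widehat f\|_{L^2(|\xi|\ge R+1)}\le R^C\norm f_{\cO_n}.
\]
\end{lemma}

\begin{proof}
We let $\eta$ stand for $\norm f_{\cO_n}$ plus a negligible quantity. For $u\ge1$, put
\[
 m(u)\coloneqq\norm f_{L^2(|x|\ge Ru^{1/p}+1)}+\|\widehat f\|_{L^2(|\xi|\ge Ru^{1/q}+1)}.
\]
Fix $\delta>0$ and $\kappa>1$ with $(1+\delta)\theta^2\kappa^2<1$. Choose $j_0=O(\log R)$ so large that $f\prec\frac12R\kappa^{j_0/p}$ and $\widehat f\prec\frac12R\kappa^{j_0/q}$.

Let $u=\kappa^j$ with $0\le j\le j_0$, and write $\Xi\coloneqq Ru^{1/q}$. Put $g\coloneqq\chi f$, where the cutoff $\chi$ vanishes for $|x|\le Ru^{1/p}$ and equals $1$ for $|x|\ge Ru^{1/p}+1$. We sum \eqref{eq:wirtinger} over the gaps of $\Lambda$ and use \eqref{eq:gaps} to obtain
\[
 \norm g^2\le(1+\delta)\theta^2\,\Xi^{-2}\norm{\xi\widehat g}^2+C\eta^2.
\]
The frequencies $|\xi|\le\kappa\Xi$ can be absorbed in the left-hand side. For $i\ge1$, the norm of $\widehat g$ on $|\xi|\ge\kappa^i\Xi$ is, up to a negligible error, at most the norm of $\widehat f$ on $|\xi|\ge\kappa^i\Xi-\ell$. The latter is at most $m(\kappa^{i+j})$, because $q>1$. The frequencies with $i+j>j_0$ contribute a negligible amount in total. Arguing in the same way for $\widehat f$, we arrive at
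\[
 \kappa^jm(\kappa^j)\le C\kappa^{j_0}\eta+C\sum_{j<i\le j_0}\kappa^im(\kappa^i).
\]
Downward induction on $j$ gives $m(1)\le C^{j_0+1}\eta\le R^C\eta$.
\end{proof}

We will also need the following observation:
\begin{equation}\label{eq:project}
 \text{if }f,\widehat f\prec R,\text{ then }f\equiv\text{ its orthogonal projection onto }E_{n^A}.
\end{equation}
Indeed, in the original variables, $f$ and $\widehat f$ live in $|x|\le n^{2\max(p,q)}$. The standard bound
\[
 \|\mathcal L^kf\|\le C_k\bigl(\|(1+|x|)^{2k}f\|+\|(1+|\xi|)^{2k}\widehat f\|\bigr)
\]
then shows that the distance from $f$ to $E_{n^A}$ is at most $C_kn^{(4\max(p,q)-A)k}\norm f$, up to a negligible error. Since $k$ is arbitrary, this distance is negligible.

\begin{proof}[Proof of Theorem~\ref{thm:gap}, parts \textup{(ii)} and \textup{(iii)}]
Let $f$ be a unit vector in $E_{n^{A^2}}$, and let $\eta$ have the same meaning as above. Take a cutoff $\chi$ equal to $1$ on $[-R-1,R+1]$ and supported in $[-R-2,R+2]$, and put $f_1\coloneqq\chi\cdot\chi(D)f$. Then $f_1,\widehat f_1\prec R+2\ell$, and $\norm{f-f_1}\le R^C\eta$ by Lemma~\ref{lem:outer}. The function $f-f_1$ and its Fourier transform are $\prec R^C$, so their sup norms are also at most $R^C\eta$. Hence $|f_1[\nu]|\le R^C\eta$ on $\cO_n$. Set
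\[
 f_2\coloneqq f_1-\sum_\nu f_1[\nu]v_\nu,
\]
where we sum over the critical nodes with $R-5L\le|\nu|\le R+2\ell$. By Lemma~\ref{lem:interpolate}, $\norm{f-f_2}\le R^C\eta$, and $f_2$ satisfies the hypotheses of Lemma~\ref{lem:confine}. Therefore $f_2,\widehat f_2\prec R-2L$, and $\norm{f_2}_{\cO_n}$ is negligible.

By \eqref{eq:project}, we have found for each $f$ a function $f^*$ in $E_{n^A}$ such that, in the original variables,
\begin{equation}\label{eq:cut}
 \norm{f^*}_{\cO_n}\le\varepsilon,\qquad\norm{f-f^*}\le n^{C_1}\norm f_{\cO_n}+\varepsilon,
\end{equation}
where $\varepsilon>0$ is negligible and independent of $f$. By \eqref{eq:hermite} and (i), we may also assume that $\norm g_{\cO_n}\le\varepsilon\norm g$ for $g$ in $E_n$.

Diagonalize the quadratic form $\norm\cdot_{\cO_n}^2$ on $E_{n^A}\ominus E_n$. Let $V_n$ be spanned by $E_n$ and the eigenvectors with eigenvalue at most $\varepsilon$. Then (ii) holds with $\varepsilon_n\coloneqq2\sqrt\varepsilon$. In the symmetric case the form is invariant under $\cF$, and hence so is $V_n$.

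Suppose now that $f\perp V_n$ and $\norm f_{\cO_n}<n^{-C_1}/4$. By \eqref{eq:cut}, $\norm{f-f^*}\le\tfrac12$. The component of $f^*$ orthogonal to $E_n$ then has $\norm\cdot_{\cO_n}$ at most $3\varepsilon$. Consequently, the component of $f^*$ orthogonal to $V_n$ has norm at most $3\sqrt\varepsilon$. This gives
\[
 1=\dist(f,V_n)\le\tfrac12+3\sqrt\varepsilon,
\]
which is false for large $n$. Thus (iii) holds.
\end{proof}

Part (iv) is vacuous when $\cN_0$ is empty, so Theorem~\ref{thm:main}(a) and Theorem~\ref{thm:invariant} are now proved.

\section{The subcritical part of the gap theorem}\label{sec:sub}

Let $\cN_0$ be subcritical, and let $\cN_0^*$ be the set of its nodes whose modulus in the original variables is at least $n^{1/A}$. Free interpolation on sparse pairs is studied in \cite{KNS,Adve}. We need a version in which the interpolant stays inside the square that contains the data.

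\begin{lemma}\label{lem:shell}
Let $t=R+O(L)$, and let $d$ be data on $\cN_0^*$ with $\norm d\le R^C$ that vanish at all nodes of modulus greater than $t$. There is a function $f$ with $f,\widehat f\prec t+1$ such that $f[\nu]-d_\nu$ is negligible on $\cN_0^*$.
\end{lemma}

\begin{proof}
We argue in the original variables. For a fixed $\kappa>1$ close to $1$, put
\[
 X_j\coloneqq\kappa^{-j/p}tX/R,\qquad Y_j\coloneqq\kappa^{-j/q}tY/R,\qquad w_j\coloneqq(X_j/Y_j)^{1/2}.
\]
We consider only the $O(\log n)$ indices $j\ge0$ with $\max(X_j,Y_j)\ge n^{1/A}$. For these, $X_j^{p-1}=(1+o(1))Y_j$ and $X_j,Y_j\ge n^c$. Say that data are of \emph{level} $j$ if they vanish at the spatial nodes with $|\lambda|>X_j$ and at the frequency nodes with $|\mu|>Y_j$. We measure such data by
\[
 \|d\|_{(j)}^2\coloneqq Y_j^{-1}\sum_\lambda|d_\lambda|^2+X_j^{-1}\sum_\mu|d_\mu|^2.
\]

Ingham's theorem \cite{Ingham} says, by duality, that data $d$ on a $(1+c)/(2a)$-separated set are interpolated by a function $\varphi$ with $\widehat\varphi$ supported in $[-a,a]$ and $\norm\varphi^2\le Ca^{-1}\norm d^2$. Let $d$ be of level $j$. Since $\cN_0$ is subcritical, the spatial nodes of $\cN_0^*$ with $|\lambda|\le X_j+w_j$ are $(1+c)/(2Y_{j+2})$-separated, provided that $\kappa$ is close enough to $1$. We can therefore interpolate $d$ at these nodes by a function $\varphi$ with $\widehat\varphi$ supported in $[-Y_{j+2},Y_{j+2}]$ and $\norm\varphi\le C\|d\|_{(j)}$.

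Multiply $\varphi$ by a smooth function that equals $1$ for $|x|\le X_j$, vanishes for $|x|\ge X_j+w_j$, and has $k$th derivative $O(w_j^{-k})$. The product $g$ takes the value $d_\lambda$ at every spatial node of $\cN_0^*$. Since $w_jY_j\ge n^c$, its spectrum is in $[-Y_{j+1},Y_{j+1}]$. The frequency nodes in this interval are $c/X_j$-separated, and $\|\widehat g\,'\|\le CX_j\norm g$. The elementary inequality $\sum|u(x_i)|^2\le C(h^{-1}\norm u^2+h\norm{u'}^2)$ for $h$-separated points then yields
\[
 X_j^{-1}\sum_{|\mu|\le Y_{j+1}}|\widehat g(\mu)|^2\le C\|d\|_{(j)}^2.
\]

We treat the frequency data in the same way and add the two functions. The sum interpolates $d$ except for a negligible error and a remainder $d'$ of level $j+1$ with $\|d'\|_{(j+1)}\le C\|d\|_{(j)}$. We start at $j=0$ and iterate. After $O(\log n)$ steps no nodes remain, and the total loss is a power of $n$. The sum of all the functions used is therefore moderate. It has the stated localization, because $w_0$ corresponds to length $1$ in the dilated variables.
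\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}, part \textup{(iv)}]
The nodes in question are those of $\cN_0^*$ with modulus less than $R-5L$. Let $d$ be data of norm $1$ on them, extended by zero. Lemma~\ref{lem:shell} with $t=R-5L$ gives a function $f_1$ with $f_1,\widehat f_1\prec R-4L$. Put
\[
 f_2\coloneqq f_1-\sum_\nu f_1[\nu]v_\nu,
\]
where we sum over the critical nodes with $R-5L\le|\nu|\le R-4L$. By Lemma~\ref{lem:interpolate}, $f_2,\widehat f_2\prec R-3L$, and $\norm{f_2}_{\cO_n}$ is negligible. The nodes of $\cN_0$ with modulus in $[R-9L,R-5L)$ are critical, so $f_2$ still interpolates $d$ there up to a negligible error.

We correct the values at the nodes of $\cN_0^*$ of smaller modulus by Lemma~\ref{lem:shell} with $t=R-9L$. The correction is negligible on $\cO_n$ and at the other nodes of $\cN_0^*$. We obtain a function $f$ with $f,\widehat f\prec R$ for which both $\norm f_{\cO_n}$ and the interpolation error are negligible. By \eqref{eq:project}, (ii), and (iii), $f$ differs by a negligible function from its projection onto $V_n$. This projection has norm at most $n^C$ and interpolates $d$ with an error of at most $\tfrac12$. Iteration gives exact interpolation.
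\end{proof}

\section{Sharpness and limitations}\label{sec:conclude}

A subcritical pair is not a uniqueness pair \cite[Theorem~1]{KNS}, so it contains no complete interpolating pair. A supercritical pair remains a uniqueness pair when a node is deleted, so it is contained in none. Hence the constant $\tfrac12$ cannot be improved in either part of Theorem~\ref{thm:main}. The pair $(\Z,\Z)$ is subcritical, and Poisson's formula is a relation among its samples. This shows that we must allow some points to be removed in part (b).

The sup norms of the functions $a_\lambda$ and $b_\mu$ grow at most polynomially. By density, \eqref{eq:formula} therefore holds with uniform convergence whenever $f$ and $\widehat f$ lie in a Sobolev space of sufficiently high order. Some smoothness is indispensable. Indeed, for $0<\beta\le\tfrac12$, the nonzero integrable Fourier-invariant function constructed in \cite{BS} vanishes on all of $(\sqrt n/[\log(\e+n)]^\beta)$, and hence on the subsequence provided by Theorem~\ref{thm:invariant}.

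Finally, our nodes are not explicit, and the proof loses a power of the scale at each step. In particular, it does not show that they give a Riesz basis of reproducing kernels in any fixed Sobolev space, and it does not characterize the complete interpolating pairs.

\begin{thebibliography}{99}

\bibitem{Adve}
A.~Adve, \emph{Density criteria for Fourier uniqueness phenomena in $\R^d$}, arXiv:2306.07475.

\bibitem{BRS}
A.~Bondarenko, D.~Radchenko, and K.~Seip, \emph{Fourier interpolation with zeros of zeta and $L$-functions}, Constr. Approx. \textbf{57} (2023), 405--461.

\bibitem{BS}
A.~Bondarenko and K.~Seip, \emph{Fourier-invariant functions with dense zero sets}, arXiv:2608.13468.

\bibitem{CR}
G.~Cassese and J.~P.~G.~Ramos, \emph{On the regularity of Fourier interpolation formulas}, arXiv:2503.15733.

\bibitem{DD}
I.~Daubechies and R.~DeVore, \emph{Approximating a bandlimited function using very coarsely quantized data: a family of stable sigma-delta modulators of arbitrary order}, Ann. of Math. (2) \textbf{158} (2003), 679--710.

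\bibitem{Gunturk}
C.~S.~G\"unt\"urk, \emph{One-bit sigma-delta quantization with exponential accuracy}, Comm. Pure Appl. Math. \textbf{56} (2003), 1608--1630.

\bibitem{Huxley}
M.~N.~Huxley, \emph{On the difference between consecutive primes}, Invent. Math. \textbf{15} (1972), 164--170.

\bibitem{Ingham}
A.~E.~Ingham, \emph{Some trigonometrical inequalities with applications to the theory of series}, Math. Z. \textbf{41} (1936), 367--379.

\bibitem{KNS}
A.~Kulikov, F.~Nazarov, and M.~Sodin, \emph{Fourier uniqueness and non-uniqueness pairs}, J. Math. Phys. Anal. Geom. \textbf{21} (2025), 84--130; arXiv:2306.14013.

\bibitem{Lysen}
T.~K.~Lysen, \emph{Critical and asymmetric Fourier uniqueness pairs}, arXiv:2509.17600.

\bibitem{RV}
D.~Radchenko and M.~Viazovska, \emph{Fourier interpolation on the real line}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{129} (2019), 51--81.

\bibitem{RS}
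J.~P.~G.~Ramos and M.~Sousa, \emph{Perturbed interpolation formulae and applications}, Anal. PDE \textbf{16} (2023), 2327--2384.

\bibitem{Seip}
K.~Seip, \emph{On the connection between exponential bases and certain related sequences in $L^2(-\pi,\pi)$}, J. Funct. Anal. \textbf{130} (1995), 131--160.

\bibitem{Zelent}
D.~Zelent, \emph{The logarithmic term in the density bound for Fourier interpolation}, arXiv:2612.39202.

\end{thebibliography}
\end{document}
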